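\documentclass[fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[title]{appendix}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\en}{\mathsf e}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title{Electroweak sphalerons at nonzero mixing angle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the axially symmetric sphaleron of the Weinberg--Salam theory exists for every mixing angle $\theta_W\in(0,\pi/2)$ and every positive Higgs mass, in particular for the physical values. More generally, we obtain a smooth static solution of finite energy for every pair of nonzero winding numbers in the axial ansatz. These classes include those of the multisphalerons, of Klinkhamer's $S^*$ and of the sphaleron--antisphaleron chains, which were known from numerical computations. We show that each solution has a strictly positive magnetic moment. Two distant solutions therefore attract, and the resulting strict binding inequalities restore the compactness lost to translations.
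\end{abstract}

\section{Introduction}

We study static solutions of the bosonic field equations of the electroweak theory. Manton \cite{M83} observed that its configuration space contains noncontractible loops, and argued that these should force the existence of a nontrivial solution. Klinkhamer and Manton \cite{KM84} named it the sphaleron. It underlies the theory of baryon number violation at high temperature \cite{KRS85}.

When the weak mixing angle $\theta_W$ is zero, the sphaleron is spherically symmetric and solves ordinary differential equations \cite{DHN74,B84}. In nature $\sin^2\theta_W\approx0.23$. Spherical symmetry is then lost, one of the fields is massless, and the sphaleron is defined by a boundary value problem in a half-plane, which has been treated numerically \cite{KKB92}. We prove that this problem has a solution in every topological class.

The fields are real one-forms $W^1,W^2,W^3,Y$ on $\R^3$ and a Higgs field $\phi\colon\R^3\to\C^2$. With $\tau_j$ the Pauli matrices, set
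\[
D\phi=d\phi-\tfrac i2(W^j\tau_j+Y)\phi,\qquad F^j=dW^j+\tfrac12\epsilon_{jkl}W^k\wedge W^l.
\]
In suitable units the energy is
\begin{equation}\label{eq:WS}
\mathcal E=\int_{\R^3}\alpha|F|^2+\beta|dY|^2+|D\phi|^2+\lambda(1-|\phi|^2)^2\,dx,
\end{equation}
where $\alpha,\beta,\lambda>0$ and $\tan^2\theta_W=\alpha/\beta$. We write $\kappa=\alpha+\beta$. The static Weinberg--Salam equations are the Euler--Lagrange equations of $\mathcal E$. Where $\phi\neq0$, a unique $SU(2)$ gauge transformation brings $\phi$ to the form $(|\phi|,0)$. In this \emph{unitary gauge}, the electromagnetic potential is
\[
A=(\beta Y-\alpha W^3)/\kappa.
\]

Let $(r,\varphi,z)$ be cylindrical coordinates and $\Pi=\{(r,z):r>0\}$. Up to a gauge transformation, the axial ansatz of \cite{KKB92,KK94,KKL08} is
\begin{equation}\label{eq:ansatz}
W^3+iW^1=\psi\,d\varphi,\quad W^2=-2a,\quad Y=-y\,d\varphi,\quad\phi=(\re h,\im h).
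\end{equation}
Here $a$ is a real one-form on $\Pi$, the functions $\psi,h$ on $\Pi$ are complex, and $y$ is real. Put $Dh=\nabla h-iah$ and $D\psi=\nabla\psi-2ia\psi$. For $X=(a,\psi,y,h)$ we then have $\mathcal E=2\pi E(X)$, where $E(X)=\int_\Pi\en\,dr\,dz$ and
\begin{align}
\en&=\sigma+r\big(4\alpha|da|^2+|Dh|^2+\lambda(1-|h|^2)^2\big),\label{eq:e}\\
\sigma&=\frac1r\Big(\alpha|D\psi|^2+\beta|\nabla y|^2+\frac14|\psi\bar h-yh|^2\Big).\label{eq:sigma}
\end{align}
The remaining gauge freedom is $X\mapsto(a+d\chi,e^{2i\chi}\psi,y,e^{i\chi}h)$.

Fix an integer $n\geq1$, the azimuthal winding number. The condition on the axis is $|\psi|=y=n$. Accordingly, let $\cA$ be the set of $X\in H^1_\loc(\Pi)$ with finite energy such that
\begin{equation}\label{eq:class}
|h|\leq1,\quad|\psi|,|y|\leq n,\quad\int_\Pi\frac{(n-|\psi|)^2+(n-y)^2}{r^3}<\infty.
\end{equation}
The pointwise bounds can be enforced by a truncation which lowers the energy, so they do not affect the equations. To return to $\R^3$ we always apply to \eqref{eq:ansatz} the $U(2)$ gauge transformation $\mathrm{diag}(1,e^{in\varphi})$. It rotates $(W^1,W^2)$ and gives
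\begin{equation}\label{eq:regular}
W^3=(\re\psi-n)\,d\varphi,\qquad Y=(n-y)\,d\varphi.
\end{equation}

Each $X\in\cA$ has a second winding number $m(X)\in\Z$, which we call its \emph{charge} and define in \S~\ref{s:charge}. It counts the half-turns of $h$ along a large semicircle, in a gauge where $\psi=n$ on the axis. Set
\[
I_m=\inf\{E(X):X\in\cA,\ m(X)=m\}.
\]

\begin{thm}\label{t:main}
Let $\alpha,\beta,\lambda>0$ and $n\geq1$. The infimum $I_m$ is attained for every $m\neq0$, and
\begin{equation}\label{eq:binding}
I_{m_1+m_2}<I_{m_1}+I_{m_2}\qquad\text{for all }m_1,m_2\neq0.
\end{equation}
Every minimizer of charge $m\neq0$ is gauge equivalent, off the axis, to a smooth finite-energy solution of the static Weinberg--Salam equations on $\R^3$. Its electromagnetic potential satisfies, as $|x|\to\infty$,
\begin{equation}\label{eq:dipole}
A=\mu\,\frac{r^2\,d\varphi}{|x|^3}+\cO\Big(\frac1{|x|^3}\Big),\qquad\mu=\frac1{4\kappa n}\int_\Pi r^2\sigma>0.
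\end{equation}
If $m$ is odd, its Higgs field vanishes somewhere on the axis.
\end{thm}

The class $(m,n)=(1,1)$ is that of the sphaleron. The classes $(1,n)$ are those of the multisphalerons \cite{KK94}, the class $(2,1)$ is that of $S^*$ \cite{K93}, and the others are those of the chains and vortex rings of \cite{KKL08}. We will see that $I_m\gtrsim|m|$. Hence the equations have infinitely many inequivalent finite-energy solutions for every choice of the couplings.

The inequality \eqref{eq:binding} has a magnetostatic meaning:
\begin{itemize}
\item far from its core, a solution is an ordinary magnetic field, and the core is seen at leading order only through the moment $\mu$;
\item by \eqref{eq:dipole} all these moments point the same way, so two cores at distance $R$ on the axis should lower $\mathcal E$ by $16\pi\kappa\mu_1\mu_2/R^3$, as two aligned magnets do.
\end{itemize}

\subsubsection*{Ideas of proof}

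The strategy comes from the work of Bronsard, Lamy, Stantejsky and Venkatraman \cite{BLSV} on particles in a nematic liquid crystal. They show that the energy of several distant nonlinear cores is the sum of the individual minima, plus the interaction of their linearized far fields, plus a smaller error. Their argument needs neither uniqueness nor nondegeneracy of the cores, and neither is known here. We prove the upper bound in an expansion of this type, and use the sign of the interaction to obtain compactness. Two further ingredients are needed.
\begin{itemize}
\item The far-field coefficients in \cite{BLSV} may vanish, and we must exclude this. The function
\begin{equation}\label{eq:q}
q=\alpha(n^2-|\psi|^2)+\beta(n^2-y^2)
\end{equation}
solves a linear equation in all of $\Pi$, core included, whose source is the nonnegative density $2\sigma$. This gives the formula for $\mu$.
\item We glue two solutions by multiplying them. Wherever one factor is purely electromagnetic, the energy density of the product has an exact expression in terms of $q$ and $\sigma$. The only gluing error comes from cutting off the massive fields, and it is exponentially small.
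\end{itemize}
A lower bound shows that a minimizing sequence can fail to be compact only by splitting along the axis. The attraction rules this out.

\subsubsection*{Related works}

The spherical solution at $\theta_W=0$ was found by Dashen, Hasslacher and Neveu \cite{DHN74}, and Burzlaff \cite{B84} proved its existence. Klinkhamer and Manton \cite{KM84} computed the magnetic moment by formal perturbation in $\theta_W$. The works \cite{KKB92,K93,KK94,KKL08} are numerical. We know of no earlier existence proof for the sphaleron at any $\theta_W>0$, or for the classes with $m\geq2$.

Taubes \cite{T82} used long-range attraction to recover compactness in his construction of a monopole--antimonopole solution with an adjoint Higgs field. The role of strict subadditivity goes back to Lions \cite{L84}. For its form in topological problems see \cite{E86,LY04}, and for multipole attraction in the Skyrme model see \cite{MSS04}. Multiplying fields to superpose solitons is Abrikosov's classical ansatz for vortices. The passage to $\R^5$ in \S~\ref{ss:far} is borrowed from the theory of vortex rings \cite{N80}.

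\subsubsection*{Further directions}

Our solutions minimize the energy in their symmetry class. We do not determine their Morse index among all fields. Nor do we prove that $2\pi I_1$, for $n=1$, equals Manton's minimax level over loops without symmetry. That equality is expected for the physical Higgs mass, but numerical work indicates that it fails for very large ones \cite{Y89}.

\subsubsection*{Plan of the article}

We define the charge in \S~\ref{s:charge}. In \S~\ref{s:up} we describe the far field of a minimizer and prove the upper bound. In \S~\ref{s:low} we prove the lower bound and Theorem~\ref{t:main}. Appendix~\ref{a:reg} contains the regularity theory.

\subsubsection*{Notations}

Constants $c,C>0$, and those implicit in $\lesssim$, depend on $\alpha,\beta,\lambda,n$. In \S~\ref{s:up} and the appendix they may also depend on the minimizers considered. Integrals over subsets of $\Pi$ are taken with respect to $dr\,dz$, and $|x|^2=r^2+z^2$. We fix a smooth function $\eta\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

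\section{Prelude: the charge of a finite-energy field}\label{s:charge}

The energy controls the winding of $\psi$ near the axis and that of $h$ far from it. For $X\in\cA$ we therefore combine the two into
\[
\omega=\eta(r)\frac\psi n+(1-\eta(r))h^2,\qquad\hat\omega=\frac{\omega}{\max(|\omega|,1/2)}.
\]
On these fields $D=\nabla-2ia$. Define the gauge-invariant function
\begin{align}
J&=\curl\big(\im(\overline{\hat\omega}D\hat\omega)+2a\big)\label{eq:J}\\
&=2\im(\overline{D_r\hat\omega}\,D_z\hat\omega)+2(1-|\hat\omega|^2)\curl a.\nonumber
\end{align}
It vanishes almost everywhere on $\{|\omega|>1/2\}$.

\begin{lem}\label{l:charge}
Let $X\in\cA$. For almost every $z$,
\begin{equation}\label{eq:Jbound}
\int_0^\infty\Big(r+\frac1r\Big)|J|\,dr\lesssim\int_0^\infty\en\,dr.
\end{equation}
Moreover there is $\varepsilon_0>0$, independent of $X$, with the following property. Call $z$ \emph{good} if it lies outside a suitable null set and $\int_0^\infty\en(r,z)\,dr\leq\varepsilon_0$. Then
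\[
\int_{\{z_1<z<z_2\}}J\in2\pi\Z\qquad\text{whenever }z_1,z_2\text{ are good}.
\]
\end{lem}

There are good values tending to $\pm\infty$. So the lemma allows us to define the charge, and bounds it:
\begin{equation}\label{eq:charge}
m(X)=\frac1{2\pi}\int_\Pi J\in\Z,\qquad|m(X)|\lesssim E(X).
\end{equation}
By \eqref{eq:J}, modifying $X$ on a compact subset of $\Pi$ does not change $m(X)$.

\begin{proof}[Proof of Lemma~\ref{l:charge}]
Hardy's inequality and $|\nabla|\psi||\leq|D\psi|$ give, for almost every $z$,
\begin{equation}\label{eq:hardy}
\int_0^\infty\frac{(n-|\psi|)^2+(n-y)^2}{r^3}\,dr\leq\int_0^\infty\frac{|D\psi|^2+|\nabla y|^2}r\,dr.
\end{equation}
We also have
\[
|\psi-nh^2|\leq n(1-|h|^2)+|\psi\bar h-yh|+(n-y).
\]
We use this inequality for $1\leq r\leq2$, and the formulas $\omega=\psi/n$ for $r\leq1$ and $\omega=h^2$ for $r\geq2$. It follows that
\[
g=(r+r^{-1})|D\omega|^2+(r+r^{-3})(1-|\omega|)^2+r|da|^2
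\]
satisfies $\int_0^\infty g\,dr\lesssim\int_0^\infty\en\,dr$. The second expression in \eqref{eq:J} gives $(r+r^{-1})|J|\lesssim g$, which proves \eqref{eq:Jbound}.

On a good horizontal line, $\|1-|\omega|\|_{H^1(0,\infty)}^2\lesssim\varepsilon_0$. For small $\varepsilon_0$ this forces $|\omega|>1/2$ on that line. Since $g$ is integrable, the same argument gives $|\omega|>1/2$ on a set of vertical lines which has positive measure both arbitrarily close to the axis and arbitrarily far from it. Consider a rectangle bounded by two good lines and two such vertical lines, avoiding the null set of lines on which the traces are not in $H^1_\loc$. By Stokes' formula, the integral of $J$ over it equals $\oint\im(\overline{\hat\omega}\,d\hat\omega)$, that is, $2\pi$ times the winding number of $\omega$. Let the rectangle exhaust the strip.
\end{proof}

Every charge occurs. Let $\vartheta\in(0,\pi)$ be the angle from the negative $z$-axis, let $t=1-\eta(|x|)$, and take
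\[
a=mt\,d\vartheta,\quad\psi=n(1-t+te^{2im\vartheta}),\quad y=n,\quad h=te^{im\vartheta}.
\]
The energy density vanishes for $|x|\geq2$. Near the axis, $|D\psi|+|\psi\bar h-yh|\lesssim r$ and $n-|\psi|\lesssim r^2$, with constants depending on $m$. So this field lies in $\cA$, and its charge is $m$.

\section{Upper bound}\label{s:up}

In this section we show that two minimizers attract each other.

\begin{prop}\label{p:up}
Let $X_1,X_2$ be minimizers with charges $m_1,m_2\neq0$, and let $\mu_1,\mu_2$ be their moments as in \eqref{eq:dipole}. For large $R$ there is $X^R\in\cA$ of charge $m_1+m_2$ with
\[
E(X^R)\leq I_{m_1}+I_{m_2}-\frac{8\kappa\mu_1\mu_2}{R^3}+o\Big(\frac1{R^3}\Big).
\]
\end{prop}

We first introduce variables adapted to the far field of a minimizer $X$. By Lemma~\ref{l:reg}, it defines a smooth solution on $\R^3$ with $|\phi|\geq1/2$ outside a ball. There we use the gauge $h=\rho>0$. This is the unitary gauge, so the three-dimensional fields are smooth across the axis. Write
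\[
p=\frac{\alpha\re\psi+\beta y}\kappa,\qquad\xi=\xi_1+i\xi_2=\psi-y,
\]
so that $A=(n-p)\,d\varphi$. The magnetic field, the massive fields and their derivatives are measured by
\begin{align*}
b&=\frac{\nabla p}r,\qquad M=\Big(a,\ \frac{\xi_1}r,\ \frac{\xi_2}r,\ 1-\rho\Big),\\
M'&=\Big(da,\ \frac{\nabla\xi_1}r,\ \frac{\nabla\xi_2-2pa}r,\ -\nabla\rho\Big).
\end{align*}
If $M$ is replaced by $\zeta M$ while $p$ is kept fixed, then $M'$ becomes $\zeta M'+\cO(|\nabla\zeta||M|)$. In these variables \eqref{eq:q} reads
\begin{equation}\label{eq:qfar}
q=\kappa(n^2-p^2)-\frac{\alpha\beta}\kappa\xi_1^2-\alpha\xi_2^2.
\end{equation}

The proposition rests on three lemmas. The first says that only the Maxwell field survives at large distances.

\begin{lem}\label{l:decay}
Let $X$ be a minimizer. Then $b,M,M'$ tend to zero at infinity, and for large $|x|$ and $T$,
\[
|M|\lesssim e^{-c|x|},\qquad\int_{\{|x|>T\}}r(|M|^2+|M'|^2)\lesssim e^{-cT}.
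\]
For any field written in these variables, at points where $b,M,M'$ are bounded, both $\en$ and $\sigma$ are of the form
\begin{equation}\label{eq:split}
r\big(\kappa|b|^2+\cO(|M|^2+|M'|^2)\big).
\end{equation}
\end{lem}

The second identifies the far field and the linear interaction. A superscript $R$ on a function denotes its translate by $R$ in the $z$ direction.

\begin{lem}\label{l:far}
Every minimizer of nonzero charge satisfies \eqref{eq:dipole}. For two such minimizers,
\begin{equation}\label{eq:green}
\int_\Pi\sigma_1q_2^R=\int_\Pi\sigma_2^Rq_1=\int_\Pi\frac{\nabla q_1\cdot\nabla q_2^R}{2r},
\end{equation}
and
\begin{equation}\label{eq:coulomb}
\liminf_{R\to\infty}R^3\int_\Pi\sigma_1q_2^R\geq8\kappa^2n^2\mu_1\mu_2.
\end{equation}
\end{lem}

The third concerns the product
\[
X_1*X_2=\Big(a_1+a_2,\ \frac{\psi_1\psi_2}n,\ \frac{y_1y_2}n,\ h_1h_2\Big).
\]
This operation is compatible with gauge transformations and preserves \eqref{eq:class}. We call $X$ \emph{electromagnetic} on an open set if $|h|=1$, $Dh=0$ and $\psi=yh^2$ there.

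\begin{lem}\label{l:product}
Let $X_1,X_2\in\cA$. On an open set where one of them is electromagnetic, the energy density of $X_1*X_2$ is
\[
\en_1+\en_2-\frac1{\kappa n^2}\Big(\sigma_1q_2+\sigma_2q_1-\frac{\nabla q_1\cdot\nabla q_2}{2r}\Big).
\]
\end{lem}

We deduce the proposition first and prove the lemmas afterwards.

\begin{proof}[Proof of Proposition~\ref{p:up}]
\textit{Step 1. Removing the massive tails.}
Let $X$ be either minimizer and $\zeta=\eta(6|x|/R)$. Define $\tilde X$ by replacing $M$ with $\zeta M$ at fixed $p$:
\[
\tilde X=\big(\zeta a,\ \zeta\psi+(1-\zeta)p,\ \zeta y+(1-\zeta)p,\ \zeta\rho+1-\zeta\big).
\]
Thus $\tilde X=X$ for $|x|<R/6$, and $\tilde X$ is electromagnetic for $|x|>R/3$. By \eqref{eq:qfar},
\[
\tilde q-q=(1-\zeta^2)\Big(\frac{\alpha\beta}\kappa\xi_1^2+\alpha\xi_2^2\Big).
\]
We have $|\xi|\leq r|M|$ and $|\nabla\xi|\lesssim r|M'|+|M|$. Hence Lemma~\ref{l:decay} gives
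\begin{equation}\label{eq:cut}
\|\tilde\en-\en\|_{L^1}+\|\tilde\sigma-\sigma\|_{L^1}+\|\tilde q-q\|_{L^\infty}+\Big\|\frac{\nabla(\tilde q-q)}{\sqrt r}\Big\|_{L^2}\lesssim e^{-cR}.
\end{equation}

We check that $\tilde X\in\cA$. The pointwise bounds in \eqref{eq:class} hold by convexity, since $|p|\leq n$. By \eqref{eq:dipole} and Lemma~\ref{l:decay},
\begin{equation}\label{eq:vacuum}
(\tilde\psi,\tilde y,\tilde h)\to(n,n,1)\qquad\text{as }|x|\to\infty,\text{ uniformly in }R.
\end{equation}
In particular $\tilde y>0$ in the modified region. There $n-|\tilde\psi|$ and $n-\tilde y$ are bounded by $C\tilde q\lesssim q+r^2|M|^2$, so the integral in \eqref{eq:class} is finite.

\medskip\noindent\textit{Step 2. The energy of the product.}
Let $X^R$ be the product of $\tilde X_1$ and the translate of $\tilde X_2$ by $R$. Near every point, at least one factor is electromagnetic. By Lemma~\ref{l:product} and \eqref{eq:cut},
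\begin{align*}
E(X^R)&=I_{m_1}+I_{m_2}+\cO(e^{-cR})\\
&\quad-\frac1{\kappa n^2}\int_\Pi\Big(\sigma_1q_2^R+\sigma_2^Rq_1-\frac{\nabla q_1\cdot\nabla q_2^R}{2r}\Big).
\end{align*}
The last two terms cancel by \eqref{eq:green}, and \eqref{eq:coulomb} gives the stated bound.

\medskip\noindent\textit{Step 3. The charge of the product.}
By Lemma~\ref{l:reg}, $|\psi_j|\to n$ uniformly as $r\to0$. Together with \eqref{eq:vacuum}, this gives a rectangle $K\Subset\Pi$, independent of $R$, with the following properties. The functions $\omega_j$ of $X_j$ satisfy $|\omega_j|\geq3/4$ outside the interior of $K$. For large $R$, the function $\omega$ of $X^R$ satisfies $|\omega|>1/2$ outside $K$ and its translate.

On $K$, the field $X^R$ is gauge equivalent to $(a_1,t\psi_1,ty_1,h_1)$, where $t=p_2^R/n\to1$ uniformly. For large $R$, the winding number of $\omega$ on $\partial K$ is therefore $m_1$. In the same way it is $m_2$ on the translate. Hence $m(X^R)=m_1+m_2$.
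\end{proof}

\subsection{The product identity}

\begin{proof}[Proof of Lemma~\ref{l:product}]
The formula is symmetric, so suppose that $X_2$ is electromagnetic. Locally choose the gauge $h_2=1$, in which $a_2=0$ and $\psi_2=y_2$. With $t=y_2/n$, the product is $(a_1,t\psi_1,ty_1,h_1)$. It differs from $X_1$ only through the density \eqref{eq:sigma}, which becomes
\[
t^2\sigma_1+\frac{\kappa n^2-q_1}r|\nabla t|^2-\frac1{2r}\nabla q_1\cdot\nabla(t^2).
\]
Now substitute $t^2=1-q_2/(\kappa n^2)$ and $\en_2=\sigma_2=\kappa n^2|\nabla t|^2/r$.
\end{proof}

\subsection{Decay of the massive fields}

\begin{proof}[Proof of Lemma~\ref{l:decay}]
In the gauge $h=\rho$ we have
\begin{align*}
\frac{\re D\psi}r&=b+\frac\beta\kappa\frac{\nabla\xi_1}r+2a\frac{\xi_2}r,\qquad\frac{\nabla y}r=b-\frac\alpha\kappa\frac{\nabla\xi_1}r,\\
\frac{\im D\psi}r&=\frac{\nabla\xi_2-2pa}r-\frac{2\beta}\kappa a\frac{\xi_1}r,\\
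|D\phi|^2&=|Dh|^2+\frac{|\psi\bar h-yh|^2}{4r^2}=|\nabla\rho|^2+\rho^2\Big(|a|^2+\frac{|\xi|^2}{4r^2}\Big).
\end{align*}
Insert these in \eqref{eq:e}. The terms in $b\cdot\nabla\xi_1$ cancel, and we find
\[
\frac\en r=\kappa|b|^2+Q(M,M')+P(b,M,M').
\]
Here $Q$ is a positive definite quadratic form. The polynomial $P$ has constant coefficients, and each of its monomials has degree at least three and is at most linear in $b$. This proves \eqref{eq:split} for $\en$, and the same computation applies to $\sigma$.

For a minimizer, $\en/r$ tends to zero at infinity by Lemma~\ref{l:reg}. The identities above then give $|b|^2+|M|^2+|M'|^2\lesssim\en/r$ outside a ball. So these quantities tend to zero, and $rQ$ is integrable.

Let $\zeta\geq0$ be a smooth function of $|x|$, compactly supported far from the origin. Vary $M$ to $(1+s\zeta^2)M$ at fixed $p$. This multiplies $W^1$, $W^2$, $W^3+Y$ and $1-\rho$ by a smooth function and fixes $A$. It is thus a smooth variation on $\R^3$, and the first variation of the energy vanishes. Since $b,M,M'$ are small, the contribution of $P$ can be absorbed, leaving
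\[
\int_\Pi r\zeta^2Q\lesssim\int_\Pi r\zeta|\nabla\zeta|Q.
\]
As $rQ$ is integrable, we may let $\zeta$ equal $0$ for $|x|\leq T$ and $1$ for $|x|\geq T+1$. Then $N(T)=\int_{\{|x|>T\}}rQ$ satisfies $N(T+1)\lesssim N(T)-N(T+1)$, so it decays exponentially.

Finally, $|M|\lesssim|D\phi|+(1-|\phi|)\lesssim Q^{1/2}$. The middle expression is Lipschitz on $\R^3$ by Lemma~\ref{l:reg}. Its exponential decay in $L^2$ therefore implies pointwise exponential decay.
\end{proof}

\subsection{Far field asymptotics}\label{ss:far}

\begin{proof}[Proof of Lemma~\ref{l:far}]
\textit{Step 1. The dipole expansion.}
In the unitary gauge $\tau_3\phi=\phi$, so the equations for $W^3$ and $Y$ contain the same Higgs current. Subtracting them gives
\[
\kappa\,d^*dA=\alpha\,d^*(W^1\wedge W^2)+j,\qquad|j|\lesssim|M||F|.
\]
The form $A=(n-p)\,d\varphi$ is coclosed, and remains so when multiplied by a radial cutoff which removes the core. By Lemma~\ref{l:decay}, the resulting form $\hat A$ satisfies $-\Delta\hat A=d^*G+\hat\jmath$ on $\R^3$, with $G$ and $\hat\jmath$ decaying exponentially.

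Moreover $A=Y-(\alpha/\kappa)\xi_1\,d\varphi$, so $\hat A/|x|\in L^2(\R^3)$ by \eqref{eq:class}. Thus $\hat A$ is the Newtonian potential of its source. Expanding the kernel, $A$ is the sum of two harmonic terms, homogeneous of degrees $-1$ and $-2$, and a remainder $\cO(|x|^{-3})$. Like $A$, each homogeneous term is a rotationally invariant multiple of $d\varphi$. The first is therefore zero, and the second is $\mu r^2d\varphi/|x|^3$ for some $\mu\in\R$. Since $|d\varphi|=1/r$, we obtain from \eqref{eq:qfar}
\begin{equation}\label{eq:vfar}
\frac q{r^2}=\frac{2\kappa n\mu}{|x|^3}+\cO\Big(\frac1{r|x|^3}\Big).
\end{equation}

\medskip\noindent\textit{Step 2. The equation for $q$.}
Multiply \eqref{eq:ELpsi} by $\bar\psi$ and \eqref{eq:ELy} by $y$, take real parts and add. This gives
\begin{equation}\label{eq:qeq}
-\dv\Big(\frac{\nabla q}r\Big)=2\sigma\qquad\text{in }\Pi.
\end{equation}
The function $q$ is bounded and nonnegative, and
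\begin{equation}\label{eq:qint}
\int_\Pi\frac{|\nabla q|^2}r+\frac{q^2}{r^3}<\infty.
\end{equation}
Choose cutoffs $\chi_k\in C_c^\infty(\Pi)$ with $0\leq\chi_k\leq1$ and $|\nabla\chi_k|\lesssim1/r$, eventually equal to $1$ on each compact set. Test \eqref{eq:qeq} for $q_1$ with $\chi_kq_2^R$. By \eqref{eq:qint}, the term containing $\nabla\chi_k$ tends to zero. Exchanging the two solutions, we obtain \eqref{eq:green}.

\medskip\noindent\textit{Step 3. The sign of the moment.}
View $v=q/r^2$ and $f=2\sigma/r$ as functions on $\R^5=\R^4\times\R$, with $r$ the radius in $\R^4$. Then \eqref{eq:qeq} becomes $-\Delta v=f$ off the axis. By \eqref{eq:qint}, both $\nabla v$ and $v/r$ lie in $L^2(\R^5)$. The axis has zero capacity, so $v\in\dot H^1(\R^5)$ solves the equation everywhere. As $f\geq0$, it follows that
\begin{equation}\label{eq:newton}
v(x)=\frac1{8\pi^2}\int_{\R^5}\frac{f(x')}{|x-x'|^3}\,dx'.
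\end{equation}
Let $\bar v(T)$ be the mean of $v$ on the sphere of radius $T$ in $\R^5$. By Newton's theorem and monotone convergence, $T^3\bar v(T)\to(8\pi^2)^{-1}\int f$. The mean of $1/r$ on that sphere is $\cO(1/T)$, so \eqref{eq:vfar} shows that the limit is also $2\kappa n\mu$. Hence
\begin{equation}\label{eq:mass}
16\pi^2\kappa n\mu=\int_{\R^5}f=4\pi^2\int_\Pi r^2\sigma.
\end{equation}
Suppose that $\sigma\equiv0$. Then $D\psi=0$, $|\psi|=y=n$ and $\psi\bar h=nh$. In the gauge $\psi=n$ we get $a=0$ and $h$ real, so $J=0$ and the charge vanishes. Thus $\mu>0$ when the charge is nonzero, and \eqref{eq:dipole} is proved.

\medskip\noindent\textit{Step 4. The interaction.}
By \eqref{eq:newton},
\[
\int_\Pi\sigma_1q_2^R=\frac1{4\pi^2}\int_{\R^5}f_1v_2^R=\frac1{32\pi^4}\iint\frac{f_1(x)f_2(x')}{|x-x'-Re_z|^3}\,dx\,dx'.
\]
Fatou's lemma and \eqref{eq:mass} give \eqref{eq:coulomb}.
\end{proof}

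\section{A lower bound by splitting}\label{s:low}

In this section we show that a minimizing sequence leaves finitely many limits which carry all of its charge.

\begin{prop}\label{p:low}
For every $m\neq0$ there are $X_1,\dots,X_L\in\cA$ with nonzero charges such that
\[
\sum_lm(X_l)=m,\qquad\sum_lE(X_l)\leq I_m.
\]
\end{prop}

Combined with the upper bound, this yields the main result.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Fix $m\neq0$. Consider all ways of writing $m=m_1+\dots+m_L$ with nonzero integers $m_l$, and assign to each the cost $\sum_lI_{m_l}$. By \eqref{eq:charge}, only finitely many cost at most $I_m$. Among those of least cost, choose one with $L$ maximal.

Apply Proposition~\ref{p:low} to each $m_l$. If it produced more than one field, we would get a longer decomposition of no greater cost. So it produces a single field, and each $I_{m_l}$ is attained. If $L\geq2$, Proposition~\ref{p:up} and $\mu_1\mu_2>0$ give $I_{m_1+m_2}<I_{m_1}+I_{m_2}$. Merging the first two terms, or deleting them if $m_1+m_2=0$, then lowers the cost. This is impossible. Hence $L=1$ and $I_m$ is attained.

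Proposition~\ref{p:up} now applies to every pair of nonzero charges and gives \eqref{eq:binding}. Smoothness is Lemma~\ref{l:reg}, and \eqref{eq:dipole} is part of Lemma~\ref{l:far}.

Finally, suppose that $\phi$ has no zero on the axis. On bounded sets we have $|\psi\bar h-yh|\leq2r|D\phi|\lesssim r$ and $n-y=r|Y|\lesssim r$. Hence $\re(\psi\bar h^2)>0$ near any bounded part of the axis. The same holds outside a large ball, where $\psi\to n$ in the unitary gauge. So $\re(\omega\bar h^2)>0$ on the boundary of a large rectangle whose left side is close to the axis. There $\omega$ has the winding number of $h^2$, and $m$ is even.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:low}]
Let $X^k$ be a minimizing sequence, with densities $J^k$ as in \eqref{eq:J}. We pass to subsequences without relabelling. Call a strip $\{j<z<j+1\}$, $j\in\Z$, \emph{light} if the energy of $X^k$ in it is less than $\varepsilon_0$, and \emph{heavy} otherwise. By \eqref{eq:Jbound}, after decreasing $\varepsilon_0$ we have $\int|J^k|\leq\pi/4$ on each light strip.

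\medskip\noindent\textit{Step 1. Locating the charge.}
Choose a good line in each light strip. Between the lines of two adjacent light strips, the integral of $J^k$ lies in $2\pi\Z$ and has modulus at most $\pi/2$. It is therefore zero.

The number of heavy strips is bounded. So there are $T_0$ and integers $z_1^k,\dots,z_L^k$, whose mutual distances tend to infinity, such that every heavy strip lies within distance $T_0$ of some $z_l^k$. Fix an integer $T>T_0$. For large $k$, let $2\pi m_l^k$ be the integral of $J^k$ between the chosen lines in the two strips $\{T<|z-z_l^k|<T+1\}$. By the previous paragraph, the integers $m_l^k$ do not depend on $T$, and their sum is $m$. They are bounded, so we may assume that $m_l^k=m_l$.

Let $\zeta_T(z)\in[0,1]$ be smooth, equal to $1$ for $|z|\leq T$ and to $0$ for $|z|\geq T+1$. For large $k$,
\begin{equation}\label{eq:local}
\Big|\frac1{2\pi}\int_\Pi\zeta_T(z-z_l^k)J^k-m_l\Big|\leq\frac14.
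\end{equation}

\medskip\noindent\textit{Step 2. Passing to the limit.}
Translate $X^k$ by $-z_l^k$. On each rectangle compactly contained in $\Pi$, the Coulomb gauge bounds $a^k$ in $H^1$. The energy and \eqref{eq:class} then bound the other fields in $H^1$. Extending the gauge functions and taking a diagonal sequence, we obtain gauges in which the translates converge to some $X_l$, weakly in $H^1_\loc(\Pi)$ and strongly in $L^4_\loc(\Pi)$.

Lower semicontinuity and \eqref{eq:hardy} show that $X_l\in\cA$. Since the centers separate, they also give $\sum_lE(X_l)\leq I_m$.

By the first expression in \eqref{eq:J}, the translates of $J^k$ converge in distributions to the density of $X_l$. By \eqref{eq:Jbound}, the region $\{r<\delta\}\cup\{r>1/\delta\}$ contributes $\cO(\delta)$ to their integrals, uniformly in $k$. We may thus let $k\to\infty$ in \eqref{eq:local}, and then $T\to\infty$. This gives $|m(X_l)-m_l|\leq1/4$, so $m(X_l)=m_l$. It remains to discard the limits of charge zero.
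\end{proof}

\begin{appendices}
\section{Regularity across the axis}\label{a:reg}

We use Uhlenbeck's theorem \cite{U82} in the following form. On a ball in $\R^3$, a smooth $SU(2)$ connection with $\|F\|_{L^{3/2}}$ below a universal constant is gauge equivalent to a coclosed one satisfying $\|W\|_{H^1}\leq C\|F\|_{L^2}$, where $C$ depends on the ball. The rest is standard elliptic regularity, as in \cite[Chapter~V]{JT80}.

\begin{lem}\label{l:reg}
Let $X$ minimize $E$ in $\cA$ at fixed charge. Then $|\psi|\to n$ uniformly as $r\to0$. Up to an $SU(2)$ gauge transformation off the axis, the fields \eqref{eq:ansatz}, \eqref{eq:regular} extend to a smooth solution of the Weinberg--Salam equations on $\R^3$. The functions $|F|$, $|dY|$, $|D\phi|$ and $1-|\phi|$ are Lipschitz on $\R^3$ and tend to zero at infinity.
\end{lem}

\begin{proof}
\textit{Step 1. The equations off the axis.}
Perturb $X$ by a smooth field with compact support in $\Pi$. Then project $h$ onto the unit disc, $\psi$ onto the disc of radius $n$, and $y$ onto $[-n,n]$. These projections do not increase any term of the energy. For the coupling term, this follows from
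\[
|\psi\bar h-yh|=|h|\,|\psi-yh/\bar h|,
\]
since $\psi$ and $yh/\bar h$ are projected onto the same disc. The resulting field lies in $\cA$ and has the charge of $X$. So $X$ is a weak solution of the unconstrained equations. With $S=\psi\bar h-yh$, these are
\begin{align}
\alpha D\cdot(r^{-1}D\psi)&=\frac{Sh}{4r},\label{eq:ELpsi}\\
\beta\dv(r^{-1}\nabla y)&=-\frac{\re(S\bar h)}{4r},\label{eq:ELy}\\
D\cdot(rDh)&=\frac{\psi\bar S-yS}{4r}-2\lambda r(1-|h|^2)h,\nonumber\\
4\alpha\,d^*(r\,da)&=\frac{2\alpha}r\im(\bar\psi D\psi)+r\im(\bar hDh).\nonumber
\end{align}
In a local Coulomb gauge this is a semilinear elliptic system in two variables, with $\psi,y,h$ bounded and $a\in H^1$. Its solutions are smooth.

The fields \eqref{eq:ansatz} are exactly those fixed by a compact symmetry group of $\mathcal E$. It is generated by the rotations about the axis and by the reflection $\varphi\mapsto-\varphi$ composed with complex conjugation. Averaging a general variation over this group shows that the full equations hold off the axis.

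\medskip\noindent\textit{Step 2. Estimates near the axis.}
Rescale a disc with center $(r_0,z_0)$ and radius $r_0/2\leq1$ to unit size. The rescaled system has uniformly bounded coefficients. The rescaled $a$ satisfies $\int|da|^2\lesssim r_0E(X)$, so it is bounded in $H^1$ in Coulomb gauge. Interior estimates then give
\[
|D\psi|\lesssim1/r\qquad\text{for }r\leq1.
\]
If $n-|\psi|\geq\varepsilon$ at $(r_0,z_0)$, the integral in \eqref{eq:class} is therefore at least $c(\varepsilon)/r_0$. This proves that $|\psi|\to n$ uniformly as $r\to0$.

Near the axis we may now use the gauge $\psi>0$, in which $|a|\lesssim|D\psi|$. By \eqref{eq:regular}, $|W|\lesssim|D\psi|+(n-\psi)/r$. Hence, in a tube around the axis,
\begin{equation}\label{eq:tube}
|W|\lesssim1/r,\qquad|W|^2\lesssim|W|/r\in L^2.
\end{equation}
The form $Y=(n-y)\,d\varphi$ is coclosed, and it lies in $H^1_\loc(\R^3)$ by \eqref{eq:class}.

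\medskip\noindent\textit{Step 3. Removing the singularity.}
The connections $W_\delta=(1-\eta(r/\delta))W$ are smooth in the tube. By \eqref{eq:tube}, they converge to $W$ in $L^4$, and their curvatures converge to $F$ in $L^2$. On a small ball $B$ centered on the axis, Uhlenbeck's theorem provides gauge transformations $u_\delta$ which make $W_\delta$ coclosed and bounded in $H^1(B)$. The transformation law bounds $u_\delta$ in $W^{1,4}(B)$, and in $H^2_\loc$ off the axis. A weak limit of $u_\delta$ thus gives a gauge in which $W,Y,\phi\in H^1(B)$ and $d^*W=d^*Y=0$.

These fields solve the equations weakly off the axis. Multiply a smooth test field by cutoffs which vanish near the axis, tend to $1$, and have gradients tending to zero in $L^2$. Since $F,dY,D\phi\in L^2$, the equations hold weakly in all of $B$.

In this gauge they express the Laplacian of $(W,Y,\phi)$ through polynomials of degree at most three in the fields, and products of a field with a first derivative. These terms lie in $L^{3/2}$, and the usual bootstrap gives smoothness. The transition functions between smooth connections are smooth, and the resulting $SU(2)$ bundle over $\R^3$ is trivial. So we obtain a global smooth solution.

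Finally, since $F\in L^2(\R^3)$, Uhlenbeck's theorem applies on every ball of some fixed radius. In Coulomb gauges for $W$ and $Y$, the same bootstrap gives $C^2$ bounds which do not depend on the center. The four functions in the statement are therefore Lipschitz. Being square integrable, they tend to zero at infinity.
\end{proof}
\end{appendices}

\end{document}
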